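\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}
\newtheorem{ex}{Example}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Aut}{{\rm Aut}}

\begin{document}
\title{A converse to the monodromy theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

The monodromy theorem of Grothendieck, Landman and Clemens \cite{sga7}, \cite{landman}, \cite{clemens} bounds the local monodromy of a family of projective manifolds in terms of its singular fibre. Let $B$ be a smooth connected projective complex curve and let $b\in B$. By a {\it family} we mean a morphism $f:Y\rightarrow B$, where $Y$ is smooth and projective, not necessarily connected. We say that $f$ has {\it type $(e_1,\ldots,e_m)$ at $b$} if
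$$f^*b=e_1D_1+\ldots+e_mD_m,$$
where the $D_i$ are smooth divisors, possibly empty or disconnected, which meet transversally. Near the special fibre, $f$ is then locally the composition of a submersion and of the monomial $x_1^{e_1}\cdots x_m^{e_m}$. For such a family, the local monodromy $T$ acting on the cohomology of the nearby fibre satisfies
\begin{equation}\label{relation}
(T^{e_1}-1)\cdots(T^{e_m}-1)=0.
\end{equation}
Thus the multiplicities control the eigenvalues of $T$, and the number of branches controls the size of its Jordan blocks.

In a few cases the implication can be reversed. The reduction of an abelian variety is read off from the monodromy, by the criteria of Serre-Tate \cite{serretate} and Grothendieck \cite{sga7}. A degeneration of $K3$ surfaces has, after base change, a Kulikov model \cite{kulikov}, \cite{pp}, whose dual complex has dimension $0$, $1$ or $2$ according as the largest Jordan block has size $1$, $2$ or $3$. There are related results in mixed characteristic \cite{lm} and for hyper-K\"ahler manifolds \cite{klsv}. For arbitrary varieties nothing of this sort is true, as the examples of Friedman \cite{friedman} and Voisin \cite{voisin} show already for finite monodromy.

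These examples leave open the problem for motives, where one keeps a piece of the cohomology and is allowed to change the variety. The Kuga-Satake variety, as used by Deligne in \cite{deligne}, is the classical instance of such a change. We consider complex local systems defined on dense Zariski open sets of $B$, and identify those which agree on a smaller open set. Such a local system $V$ {\it occurs} in the family $f$ if it is a direct summand of $\bigoplus_kR^kf_*\C$, and it is of {\it geometric origin} if it occurs in some family. The problem is to decide which singular fibres are possible for the families in which $V$ occurs. We show that (\ref{relation}) is the only restriction on their type.

\begin{theo}\label{main}
Let $V$ be a local system of geometric origin on a dense open set of $B$, with local monodromy $T$ at $b$. For positive integers $m,e_1,\ldots,e_m$, the following are equivalent.
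\begin{enumerate}
\item\label{alg} $(T^{e_1}-1)\cdots(T^{e_m}-1)=0$.
\item\label{geo} $V$ occurs in a family $Y\rightarrow B$ of type $(e_1,\ldots,e_m)$ at $b$.
\end{enumerate}
\end{theo}

No base change is made, and nothing is assumed about the rest of the cohomology of the family from which $V$ comes. In particular, the size of the Jordan blocks has an exact geometric meaning.

\begin{coro}\label{dual}
Let $k+1$ be the size of the largest Jordan block of $T$. Among the families in which $V$ occurs and whose fibre over $b$ has simple normal crossing support, the smallest dimension of the dual complex of this fibre is $k$. If $T$ is unipotent, the minimum is attained by a reduced fibre.
\end{coro}

The same results hold for variations of Hodge structure, up to Tate twist (Corollary \ref{hodge}). It follows that a geometric variation of Hodge level $k$ comes from a degeneration with dual complex of dimension at most $k$. This is predicted by the generalized Hodge conjecture \cite{grothendieck}, according to which it should come from a family of $k$-folds.

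Section \ref{sec1} treats the case $T=1$, which is needed as a first step. It uses the Hecke eigensheaves of \cite{fgv} and the middle convolution of Katz \cite{katz}. The idea of recovering a local system geometrically from its eigensheaf appears, for rigid local systems, in the work of Yun \cite{yun} and F{\ae}rgeman \cite{faergeman}. Here the eigensheaf serves to move singular fibres.

The main point is in section \ref{sec2}. We pull $V$ back to $\C^m$ by the monomial $\prod x_i^{e_i}$. Relation (\ref{relation}) says exactly that the intermediate extension has no vanishing cycle at the origin. Integrating over the hyperplanes $\sum x_i=u$ therefore gives a sheaf with no singularity at $u=0$, and this operation can be inverted. In section \ref{sec3}, we compactify the inverse operation without adding components to the special fibre.

\section{The case of trivial local monodromy\label{sec1}}

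\subsection{Sheaves of geometric origin}

All varieties are complex and quasi-projective. The {\it constituents} of a constructible complex are the simple subquotients of its perverse cohomology sheaves. A simple perverse sheaf on $S$ will be called {\it geometric} if it is, up to shift, a direct summand of $Rg_*\C$ for some projective $g:Z\rightarrow S$ with $Z$ smooth. A complex is geometric if all its constituents are. By the decomposition theorem \cite{bbd}, an irreducible local system on an open set of $B$ is of geometric origin if and only if its intermediate extension is geometric. The next lemma is standard.

\begin{lemm}\label{geometric}
i) For any morphism $g:Z\rightarrow S$, the complex $Rg_!\C$ is geometric. Its class in the Grothendieck group of perverse sheaves is invariant under Verdier duality.

ii) Geometric complexes are stable under $g^*$, $Rg_!$ and tensor product.

iii) Let $P$ be a simple perverse sheaf. If $g^*P$ is geometric for some $g$ whose image contains a dense open subset of the support of $P$, then $P$ is geometric.
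\end{lemm}
{\bf Proof.} i) If $g$ is projective and $Z$ is smooth, this follows from the decomposition theorem and Poincar\'e duality. In general, a dense open subset of $Z$ is also a dense open subset of a smooth variety projective over $S$. We conclude by excision and induction on the dimension.

ii) It is enough to treat simple perverse sheaves. These are summands of complexes as in i), and such complexes are stable under the three operations by base change and the K\"unneth formula.

iii) After restricting $g$ to a locally closed subvariety, we may suppose that it is a finite \'etale cover of a smooth dense open subset $j:U\hookrightarrow S$ of the support. Then $P$ is a constituent of $j_!j^*P$, which is a summand of $Rg_!g^*P$.
\cqfd

As local systems of geometric origin are semisimple and we allow disjoint unions of families, we can always treat their irreducible summands one at a time.

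\subsection{Local systems on a complete curve}

Let $C$ be a smooth connected projective curve of genus $g\geq3$. Let $V$ be an irreducible local system of rank $n$ defined on the whole of $C$, and let $\Bun$ be the stack of vector bundles of rank $n$ on $C$. The Hecke stack parametrizes the triples $(x,E',E)$ with $E'\subset E$ and $E/E'\cong\C_x$. Both maps
$$p:(x,E',E)\mapsto(x,E'),\qquad (x,E',E)\mapsto(x,E)$$
are $\PP^{n-1}$-bundles over $C\times\Bun$. Write $h(x,E',E)=E$. We use the following two results.

\medskip

a) (Frenkel-Gaitsgory-Vilonen \cite{fgv}, Gaitsgory \cite{gaitsgory}.) There is a Hecke eigensheaf $\Aut_V$ on $\Bun$. It is perverse, is simple on each connected component, and satisfies
\begin{equation}\label{hecke}
Rp_*h^*\Aut_V[n-1]\cong V\boxtimes\Aut_V.
\end{equation}

b) The support of $\Aut_V$ is all of $\Bun$. Indeed, by the geometric Langlands equivalence for $GL_n$ \cite{glc4}, the eigensheaf is unique up to tensor product with a complex of vector spaces. By \cite[Theorem 6.1.3]{glc1}, its characteristic cycle is the global nilpotent cone, which contains the zero section.

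\begin{lemm}\label{autgeom}
If $V$ is of geometric origin, the pull-back of $\Aut_V$ to any smooth chart of a component of $\Bun$ of large degree is geometric.
\end{lemm}
{\bf Proof.} We follow Laumon's construction, as given in \cite[Section 3]{fgv}. It starts from the intermediate extension, on the stack of torsion sheaves, of a local system whose pull-back to a configuration space of points of $C$ is $V\boxtimes\cdots\boxtimes V$. This sheaf is geometric on charts by Lemma \ref{geometric}. One then performs smooth pull-backs, intermediate extensions, and Fourier transforms on vector bundles whose fibres are the spaces ${\rm Hom}(\Omega_C^{\otimes(r-1)},E)$, with $E$ a coherent sheaf of rank $r$.

The scalar automorphisms of $E$ act on these spaces by homotheties, so the sheaves being transformed are $\Gm$-equivariant. The Fourier transform of such a sheaf is an iterated extension of the Radon transform of its projectivization and of complexes obtained from it by restriction and direct image to the base \cite{brylinski}. It is thus geometric by Lemma \ref{geometric}, ii). The final sheaf is the pull-back of $\Aut_V$ by a smooth map onto a dense open substack of the component, and Lemma \ref{geometric}, iii) applies.
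\cqfd

\begin{prop}\label{complete}
If $V$ is of geometric origin and $\Sigma\subset C$ is finite, then $V$ occurs in a family which is smooth over the points of $\Sigma$.
\end{prop}
{\bf Proof.} Choose $d$ large and prime to $n$. The moduli space $M$ of stable bundles of rank $n$ and degree $d$ is smooth and projective, and $\Aut_V$ descends to a simple perverse sheaf on it, up to shift. By Lemma \ref{autgeom}, this sheaf is a shifted summand of the direct image of $\C$ under some map $Z\rightarrow M$, with $Z$ smooth and projective.

A subbundle $F$ of rank $r$ of a general bundle $E'$ of degree $d-1$ satisfies \cite{lange}
$$r(d-1)-n\deg F\geq r(n-r)(g-1).$$
For $0<r<n$ this gives $n(\deg F+1)<rd$, since $g\geq3$. Hence every $E\supset E'$ with quotient of length one is stable. Choose a smooth map from a smooth connected variety $R$ to the component of degree $d-1$, such that all the bundles $E'$ in its image have this last property. By b), we may shrink $R$ so that $\Aut_V$ is a non-zero local system on it, up to shift.

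Let ${\cal H}\rightarrow C\times R$ be the pull-back of the projective bundle $p$. The map ${\cal H}\rightarrow C\times M$ given by $(x,E)$ is smooth. Therefore
$${\cal X}:={\cal H}\times_MZ$$
is smooth over $C\times Z$, hence over $C$. The morphism $q:{\cal X}\rightarrow C\times R$ is projective, and by (\ref{hecke}) a shift of $V\boxtimes\Aut_V|_R$ is a summand of $Rq_*\C$.

For $x\in\Sigma$ the variety ${\cal X}_x$ is smooth, so a general point $\rho\in R$ is a regular value of all the maps ${\cal X}_x\rightarrow R$. Since ${\cal X}$ is smooth over $C$, the proper map $q$ is then smooth over a neighbourhood of $\Sigma\times\{\rho\}$. The required family is obtained by resolving the singularities of $q^{-1}(C\times\{\rho\})$, which lie away from $\Sigma$.
\cqfd

\subsection{Middle convolution}

For a root of unity $\lambda\neq1$, let ${\cal K}_\lambda$ be the rank one local system on $\Gm$ with monodromy $\lambda$. The middle convolution of a local system $V$ on an open set of $\A^1$ is the local system with general fibre
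$$MC_\lambda(V)_t=H^1\big(\PP^1,j_*(V(x)\otimes{\cal K}_\lambda(t-x))\big),$$
where $j$ is the inclusion of an open set of the $x$-line on which both factors are defined. If $V$ is irreducible of rank at least $2$, then $MC_\lambda(V)$ is irreducible and $MC_{\lambda^{-1}}MC_\lambda(V)=V$.

Suppose moreover that neither $\lambda$ nor $\lambda^{-1}$ is an eigenvalue of a local monodromy of $V$, and that the monodromy at $\infty$ is a scalar different from $1$. Then the local monodromies of $MC_\lambda(V)$ are as follows (\cite[Chapters 2, 3]{katz}, \cite[1.8]{dettweiler}). At a finite point, a Jordan block of size $l$ and eigenvalue $\alpha$ gives a block of eigenvalue $\alpha\lambda$, whose size is $l$ if $\alpha\neq1$ and $l-1$ if $\alpha=1$. All the other blocks are trivial of size one. At $\infty$ the monodromy is semisimple.

\begin{lemm}\label{mc}
Let $b\in\A^1$. If $V$ occurs in a family which is smooth over $b$, then so does $MC_\lambda(V)$, for any root of unity $\lambda\neq1$. In particular $MC_\lambda$ preserves geometric origin.
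\end{lemm}
{\bf Proof.} Let $f:X\rightarrow\PP^1$ be the given family. We discard the components on which $f$ is constant. Let $N$ be the order of $\lambda$, and let ${\cal Y}$ be the pull-back of $X$ by
$$\PP^1\times\A^1\rightarrow\PP^1,\qquad(y,t)\mapsto x=t-y^N.$$
Let $Y\rightarrow{\cal Y}$ be the functorial resolution, which commutes with smooth morphisms \cite[Theorem 3.36]{kollar}. We check that $t:Y\rightarrow\A^1$ is smooth over $b$.

Where $y\neq\infty$, the variety ${\cal Y}$ is $f^{-1}(\A^1)\times\A^1$, and $t=f+y^N$. At a critical point of $t$ we have $y=0$ and $df=0$, so that $t\neq b$. Near $y=\infty$, the functions $t$ and $\eta=y^{-1}(ty^{-N}-1)^{-1/N}$ are \'etale coordinates, and $1/x=\eta^N$. There ${\cal Y}$ is \'etale locally the product of a fixed variety with the $t$-line, and so is $Y$.

By the decomposition theorem for $Y\rightarrow\PP^1\times\A^1$, the local system with general fibre $H^1(\PP^1,j_*V(t-y^N))$ is a summand of the cohomology of the fibres $Y_t$. It has $MC_\lambda(V)$ as an eigenspace for the action of the $N$-th roots of unity on $y$. It remains to take a smooth compactification of $Y$ over $\PP^1$.
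\cqfd

\begin{prop}\label{trivial}
Let $V$ be of geometric origin on an open set of $\PP^1$, with trivial local monodromy at $b$. Then $V$ occurs in a family which is smooth over $b$.
\end{prop}
{\bf Proof.} We may take $V$ irreducible, and choose the coordinate so that $\infty$ is neither $b$ nor a singular point of $V$. The eigenvalues of the local monodromies are roots of unity. Let $\nu(V)$ be the sum of the numbers $l-1$, where $l$ runs through the sizes of the Jordan blocks at all points of $\PP^1$. We argue by induction on $\nu(V)$.

If $\nu(V)=0$, all local monodromies have finite order. There is then a cyclic cover $\pi:C\rightarrow\PP^1$ of genus at least $3$, unramified over $b$, such that $\pi^*V$ extends to $C$. We apply Proposition \ref{complete} to the summands of $\pi^*V$, with $\Sigma=\pi^{-1}(b)$, and compose the families with $\pi$. This suffices because $V$ is a summand of $\pi_*\pi^*V$.

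If $\nu(V)>0$, there is a point $a\neq b$ with a Jordan block of size at least $2$. Using an auxiliary singular point, we can find a rank one local system $L$ of finite order, unramified at $b$, such that in $V\otimes L$ this block has eigenvalue $1$ and the monodromy at $\infty$ is a non-trivial scalar. For a suitable root of unity $\lambda$, the description above applies to $V'=MC_\lambda(V\otimes L)$. It shows that $V'$ is unramified at $b$ and that $\nu(V')<\nu(V)$. By induction and Lemma \ref{mc}, the local system $V\otimes L=MC_{\lambda^{-1}}(V')$ occurs in a family smooth over $b$. Finally, we take the fibre product of this family with the cyclic cover defined by $L$, and resolve the singularities, which lie away from $b$.
\cqfd

\section{A transformation which removes the local monodromy\label{sec2}}

Fix $m\geq2$ and positive integers $e_1,\ldots,e_m$, with sum $e$. On the torus $G=(\C^*)^m$ we have the two functions
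$$s(x)=x_1^{e_1}\cdots x_m^{e_m},\qquad\ell(x)=x_1+\ldots+x_m.$$
Restricted to $G^\circ=\{x\in G,\ \ell(x)\neq0\}$, they define a correspondence from $\Gm$ to itself, and hence two functors on constructible complexes on $\Gm$:
$$\Psi=R\ell_!\,s^*,\qquad\Phi=Rs_!\,\ell^*.$$
Their kernels are hypergeometric; for $e_i=1$ they are the sheaves attached to the Dwork family in \cite{katzdwork}.

A complex on $\Gm$ is called {\it negligible} if its cohomology sheaves are locally constant on all of $\Gm$. The negligible simple perverse sheaves are the shifted rank one local systems, which are also the simple perverse sheaves of Euler characteristic zero. Both functors preserve negligible complexes, since $s$ and $\ell$ are homogeneous. The result of this section is the following.

\begin{prop}\label{transform}
Let $V$ be an irreducible local system of geometric origin whose monodromy at $0$ satisfies (\ref{relation}). Assume that its intermediate extension $P$ to $\Gm$ is not negligible. Then there is a geometric simple perverse sheaf $W$ on $\Gm$, with trivial local monodromy at $0$, such that $P$ is a constituent of $\Phi(W)$.
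\end{prop}
Here $W$ may be supported at a point of $\Gm$. We shall find it among the constituents of $\Psi(P)$.

\begin{lemm}\label{unramified}
Every non-negligible constituent of $\Psi(P)$ has trivial local monodromy at $0$.
\end{lemm}
{\bf Proof.} Embed $G\subset\C^m\subset\PP^m$, with homogeneous coordinates $x_0,\ldots,x_m$. Let $F$ be the intermediate extension to $\PP^m$ of the perverse sheaf $s^*P[m-1]$ on $G$. It is equivariant under the group $G_0={\rm Ker}\,s$. This group is transitive on each $G$-orbit contained in $\PP^m\setminus G$, because $s$ maps the stabilizer of such an orbit onto $\Gm$. Consider the hyperplanes
$$H_u=\{\ell=ux_0\},\qquad u\in\A^1.$$
We claim that $H_0$ is non-characteristic for $F$. This means that no non-zero conormal vector of $H_0$ lies in the singular support of $F$.

By equivariance, the covectors in the singular support vanish on the tangent spaces to the $G_0$-orbits. Away from the origin of $\C^m$, it is thus enough to see that $H_0$ is transverse to these orbits. At a point of $G$, tangency would mean that $\sum dx_i$ is proportional to $\sum e_i\,dx_i/x_i$. Then $x_i=ce_i$ with $c\neq0$, so $\ell(x)=ce\neq0$ and the point is not on $H_0$. Any other orbit is open in a coordinate subspace of $\PP^m$, and the only coordinate subspace contained in $H_0$ is the origin.

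Near the origin, $F$ is the intermediate extension of a local system on the complement of the coordinate hyperplanes, with commuting monodromies $T^{e_1},\ldots,T^{e_m}$. By \cite{ggm}, a perverse sheaf constructible with respect to these hyperplanes is described by vector spaces $F_I$, for $I\subset\{1,\ldots,m\}$, which are exact functors of the sheaf. Its characteristic cycle is
$$\sum_I\dim F_I\cdot[T^*_{\{x_i=0,\ i\in I\}}\C^m].$$
For the extension by zero and for the full direct image, each $F_I$ is the fibre of the local system, and the canonical map from the first to the second is $\prod_{i\in I}(T^{e_i}-1)$. For the intermediate extension we therefore have
$$F_I={\rm Im}\,\prod_{i\in I}(T^{e_i}-1).$$
By (\ref{relation}), the term $I=\{1,\ldots,m\}$ vanishes. None of the other conormal spaces contains $\sum dx_i$, and the claim is proved.

Let $K$ be the complex on $\A^1$ with stalks $R\Gamma(H_u,F)$, obtained by pulling $F$ back to the total space of the pencil and taking the direct image. By the claim and compactness, $H_u$ is non-characteristic for all small $u$. Hence $K$ has locally constant cohomology near $0$ \cite[Propositions 5.4.4, 5.4.13]{ks}, and its constituents have trivial monodromy there.

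Over $\Gm$, the part $H_u\cap G$ contributes $\Psi(P)[m-1]$ to $K$. If $O$ is another $G$-orbit, the homotheties trivialize the family $(H_u\cap O)_{u\neq0}$, and the cohomology sheaves of $F$ are locally constant on $O$. The contribution of $O$ is thus negligible. It follows that $K|_{\Gm}$ and $\Psi(P)$ have the same non-negligible constituents.
\cqfd

To go back from $\Psi(P)$ to $P$, we use the multiplicative convolution $A*A'=R\mu_!(A\boxtimes A')$, where $\mu$ is the group law of $\Gm$. By Gabber and Loeser \cite[3.7]{gl} (see also \cite{kraemer}), modulo negligible complexes it is exact in each variable for the perverse $t$-structure, and makes perverse sheaves into a Tannakian category. The unit is the skyscraper sheaf $\delta_1$. The dual of $A$ is $A^\vee=\iota^*\mathbb{D}A$, where $\iota$ is the inversion and $\mathbb{D}$ is Verdier duality.

\begin{lemm}\label{inversion}
$P$ is a constituent of $\Phi\Psi(P)$.
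\end{lemm}
{\bf Proof.} Let $\Lambda=\{y\in G,\ \ell(y)=1\}$, and let $H$ be the direct image with compact supports of $\C$ under $s:\Lambda\rightarrow\Gm$. Writing $x=uy$ identifies $G^\circ$ with $\Gm\times\Lambda$, in such a way that $\ell(x)=u$ and $s(x)=u^es(y)$. Denoting by $[e]$ the $e$-th power map, we get
$$\Psi(P)=[e]^*(P*\iota^*H),\qquad\Phi(W)=([e]_*W)*H.$$
The identity is a direct summand of $[e]_*[e]^*$. Hence $P*\iota^*H*H$ is a direct summand of $\Phi\Psi(P)$.

Now $\Lambda$ is the complement of $m+1$ hyperplanes in general position in $\PP^{m-1}$, so $\chi(\Gm,H)=(-1)^{m-1}$. Some non-negligible simple perverse sheaf $A$ therefore has a non-zero coefficient in the class of $H$. By Lemma \ref{geometric}, i), the same holds for $\mathbb{D}A$. Thus $A$ is a constituent of $H$, and $A^\vee$ is a constituent of $\iota^*H$. By exactness, every non-negligible constituent of $P*A^\vee*A$ is a constituent of $P*\iota^*H*H$. The evaluation map $A^\vee*A\rightarrow\delta_1$ is surjective in the Tannakian category, so $P$ is one of them.
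\cqfd

{\bf Proof of Proposition \ref{transform}.} By Lemma \ref{inversion} and the long exact sequences of perverse cohomology, $P$ is a constituent of $\Phi(W)$ for some constituent $W$ of $\Psi(P)$. This $W$ is geometric by Lemma \ref{geometric}. It is not negligible, since $P$ is not, and Lemma \ref{unramified} applies to it.
\cqfd

\section{The general case\label{sec3}}

We first recall why \ref{geo} implies \ref{alg} in Theorem \ref{main}. The restriction of a family of type $(e_1,\ldots,e_m)$ to a small circle around $b$ is isomorphic to a fibration $\partial\rightarrow S^1$, where $\partial$ is the boundary of the real oriented blow-up of $Y$ along the $D_i$ (see \cite{acampo}). Consider the part of $\partial$ lying over $D_i\setminus\bigcup_{j<i}D_j$. The circle acts on it by rotating the normal directions to $D_i$, and this action covers the $e_i$-fold rotation of $S^1$. So $T^{e_i}$ is the identity on the cohomology with compact supports of its fibre. The cohomology of the nearby fibre thus has a $T$-stable filtration with $m$ steps, whose graded pieces are annihilated by the respective operators $T^{e_i}-1$. This gives (\ref{relation}).

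We now assume \ref{alg} and make some reductions. Choose a finite map $\pi:B\rightarrow\PP^1$, unramified over $0$, such that $\pi^{-1}(0)$ consists of $b$ and of points where $V$ is defined. The monodromy of $\pi_*V$ at $0$ satisfies (\ref{relation}), and $V$ is a summand of $\pi^*\pi_*V$. The pull-back of a family of type $(e_1,\ldots,e_m)$ at $0$ has the same type at $b$, once its singularities over the other points are resolved. So we may suppose that $B=\PP^1$, that $b=0$, and that $V$ is irreducible.

If $m=1$, we apply Proposition \ref{trivial} to $[e_1]^*V$ and compose the resulting family with $[e_1]$. If $V$ extends to a local system on $\Gm$, it has rank one and $T^{e_i}=1$ for some $i$, so it occurs in $[e_i]:\PP^1\rightarrow\PP^1$. We exclude these two cases from now on.

Let $W$ be given by Proposition \ref{transform}. There is a family
$$f:X\rightarrow\PP^1,$$
smooth over $0$, such that a shift of $W$ is a summand of $Rf_*\C|_{\Gm}$. Indeed, if $W$ has full support, this is Proposition \ref{trivial} together with the decomposition theorem, and otherwise we take for $X$ a point. We may assume that $X$ is connected, and that $f^*\infty$ is a divisor with simple normal crossing support, possibly empty.

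Consider the $\PP^{m-1}$-bundle over $X$
$$Q=\{(z,x)\in X\times\PP^m,\ x\in H_{f(z)}\},$$
where $H_\infty=\{x_0=0\}$. On $Q$, the rational function $s=\prod_{i\geq1}(x_i/x_0)^{e_i}$ has divisor
\begin{equation}\label{divisor}
{\rm div}\,s=\sum_{i=1}^me_iD_i-D_\infty,
\end{equation}
where
$$D_i=\{x_i=0\},\qquad D_\infty=e\,(D_0+f^*\infty),\qquad D_0=\{x_0=\ell=0\}.$$

\begin{lemm}\label{snc}
The divisors $D_i$ are smooth. Together with the components of $f^*\infty$, they form a simple normal crossing divisor $\Delta$ on $Q$.
\end{lemm}
{\bf Proof.} Over $\{f\neq0\}$ we have $x_0=\ell/f$, and $Q$ is the product of this open set with the projective space with coordinates $x_1,\ldots,x_m$. The divisors $D_0,\ldots,D_m$ come from the hyperplanes $\ell=0$ and $x_i=0$, which are in general position, while $f^*\infty$ comes from the first factor.

Near $f^{-1}(0)$, the map $f$ is smooth. So $Q$ is there smooth over the blow-up of $\PP^m$ along $\{x_0=\ell=0\}$. This centre is transverse to all intersections of the hyperplanes $x_i=0$, $i\geq1$. Their inverse images and the exceptional divisor therefore have simple normal crossings.
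\cqfd

Let $U=Q\setminus\Delta=\{(z,x)\in X\times G,\ f(z)=\ell(x)\}$, and let $U_t$ be the fibres of $s:U\rightarrow\Gm$. The next lemma ensures that $V$ survives in the cohomology of a compactification.

\begin{lemm}\label{interior}
For some $k$, $V$ is a subquotient of the local system whose general fibre is the image of $H^k_c(U_t,\C)\rightarrow H^k(U_t,\C)$.
\end{lemm}
{\bf Proof.} The open part $\{\ell\neq0\}$ of $U$ contributes $\Phi(Rf_*\C|_{\Gm})$ to $Rs_!\C_U$, and $P$ is a constituent of this complex. The closed part $\{\ell=0\}$ is stable under the homotheties in $x$, so its contribution is negligible. Thus $V$ is a subquotient of some local system $H^k_c(U_t,\C)$.

By successive blow-ups of strata of $\Delta$ and of its total transforms, we obtain a smooth projective $Q'\supset U$ on which $s$ is a morphism. Let $S'$ be an open stratum of $Q'\setminus U$ along which $s$ is neither $0$ nor $\infty$, and let $S$ be the open stratum of $\Delta$ below it. The normal bundles of the components of $\Delta$ containing $S$ define a principal torus bundle over $S$, and $S'$ is its quotient by a subtorus. On $S'$, the function $s$ transforms by the character of the torus whose exponents are the orders of $s$ along these components. This character is non-trivial by (\ref{divisor}). Hence $s:S'\rightarrow\Gm$ is a locally trivial fibration, and $Rs_!\C_{S'}$ is negligible.

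It follows that the kernel and cokernel of $H^k_c(U_t,\C)\rightarrow H^k(Q'_t,\C)$ have only irreducible subquotients which extend to local systems on $\Gm$. By Poincar\'e duality, the same is true for $H^k(Q'_t,\C)\rightarrow H^k(U_t,\C)$. As $V$ does not extend to $\Gm$, it is a subquotient of the image of the composite map.
\cqfd

The variety $Q'$ is not suitable for our purpose, since its fibre over $0$ may have new components, with new multiplicities. We remove the base points of $s$ in another way.

\begin{lemm}\label{basepoints}
There is a surjective morphism $Y\rightarrow Q$, finite and flat over $U$, with $Y$ smooth, connected and projective, such that $s$ induces a family $Y\rightarrow\PP^1$ of type $(e_1,\ldots,e_m)$ at $0$.
\end{lemm}
{\bf Proof.} We modify $Q$ in $m$ steps. Each step preserves the form (\ref{divisor}) of the divisor of $s$, with $D_\infty$ effective, and with the $D_i$ and the components of $D_\infty$ smooth and transverse. The $i$-th step makes $D_i$ disjoint from $D_\infty$, a property which persists in the later steps.

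By Kawamata's covering lemma \cite[Proposition 4.1.12]{lazarsfeld}, we first pass to a smooth finite flat cover on which $D_\infty$ is divisible by $e_i$, the $D_j$ remain reduced and smooth, and the whole divisor still has simple normal crossing support. Suppose that $D_i$ meets $D_\infty$, and let $Z$ be a connected component of its intersection with a component of $D_\infty$. Then $Z$ is smooth of codimension two, and is not contained in any $D_j$ with $j\neq i$. Let $\sigma$ be the blow-up of $Z$, with exceptional divisor $E$. Formula (\ref{divisor}) holds on the blow-up, with the strict transforms of the $D_j$ and with
$$D'_\infty=\sigma^*D_\infty-e_iE.$$
This divisor is again effective and divisible by $e_i$. The strict transform of $D_i$ is isomorphic to $D_i$, and the restriction of $D'_\infty$ to it is $D_\infty|_{D_i}-e_iZ$. After finitely many such blow-ups this restriction is zero, which completes the step.

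At the end, the zeros and the poles of $s$ are disjoint. So $s$ is a morphism, with $s^*0=\sum e_iD_i$. All the centres lie over $\Delta$, hence the map to $Q$ is finite and flat over $U$.
\cqfd

{\bf Proof of Theorem \ref{main}.} Let $U'\subset Y$ be the inverse image of $U$. For general $t$, the composite
$$H^k_c(U_t,\C)\rightarrow H^k_c(U'_t,\C)\rightarrow H^k(Y_t,\C)\rightarrow H^k(U'_t,\C)\rightarrow H^k(U_t,\C),$$
in which the last arrow is the trace, is a non-zero multiple of the natural map. By Lemma \ref{interior}, $V$ is a subquotient of the local system $H^k(Y_t,\C)$. The latter is semisimple, so $V$ occurs in the family of Lemma \ref{basepoints}.
\cqfd

{\bf Proof of Corollary \ref{dual}.} The dimension is at least $k$ by the classical monodromy theorem. Let $N$ be such that $T^N$ is unipotent, with $N=1$ if $T$ is unipotent. Theorem \ref{main}, with $m=k+1$ and all $e_i$ equal to $N$, gives a family in which at most $k+1$ components of the special fibre meet, all of multiplicity $N$.
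\cqfd

\begin{ex}{\rm
Take $m=2$ and $e_1=e_2=1$. The fibre $U_t$ has equation $x_1(f(z)-x_1)=t$. It is the double cover of $f^{-1}(\A^1)$ branched along the two fibres $f=\pm2\sqrt t$. When $t$ tends to $0$ these fibres come together, and the cover breaks into two copies of $f^{-1}(\A^1)$ glued along the smooth divisor $f^{-1}(0)$. The proof shows that this elementary degeneration accounts for every local system of geometric origin on the line with $(T-1)^2=0$.}
\end{ex}

We end with the version for Hodge structures.

\begin{coro}\label{hodge}
Let $\mathbb{V}$ be a rational subvariation of Hodge structure of the cohomology of a family $X\rightarrow B$, over a dense open set. If its monodromy at $b$ satisfies (\ref{relation}), then a Tate twist of $\mathbb{V}$ is a direct summand, as a variation of Hodge structure, of the cohomology of a family of type $(e_1,\ldots,e_m)$ at $b$. If $\mathbb{V}$ has Hodge level at most $k$, such a family exists with $m=k+1$ and suitable $e_i$.
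\end{coro}
{\bf Proof.} Apply Theorem \ref{main} to $\mathbb{V}\otimes\C$. After taking a disjoint union of products with projective spaces, we get a family $f:Y\rightarrow B$ of the required type such that $\mathbb{V}\otimes\C$ is a summand of $\mathbb{L}\otimes\C$, where $\mathbb{L}=R^jf_*\mathbb{Q}$ for a single $j$. Let $J$ be the space of morphisms of local systems $\mathbb{L}\rightarrow\mathbb{V}$. The evaluation map
$$\mathbb{L}\otimes J\rightarrow\mathbb{V}$$
is surjective. By the theorem of the fixed part \cite{schmid}, it is a morphism of variations of Hodge structure, where $J$ is a sub-Hodge structure of $\mathbb{L}_o^*\otimes\mathbb{V}_o$ for a general point $o\in B$. Up to Tate twist, $J$ is therefore a summand of the cohomology of the fixed variety $Z=Y_o\times X_o$. Polarizable variations are semisimple, so a Tate twist of $\mathbb{V}$ is a summand of the cohomology of $Y\times Z\rightarrow B$. This family has the same type as $Y$.

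The last assertion follows because the Jordan blocks of a variation of level at most $k$ have size at most $k+1$ \cite[Theorem 6.1]{schmid}.
\cqfd

\begin{rema}{\rm
The same proof gives one family having a given type at finitely many points where (\ref{relation}) holds, since all these points can be placed in $\pi^{-1}(0)$. It gives no control of the remaining singular fibres, and the dimension of $Y$ is in general very large. In particular it does not prove the prediction of the generalized Hodge conjecture on the dimension of the fibres.}
\end{rema}

\end{document}
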